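\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Global Solutions for Relativistic Stars]{Global Existence of Entropy Solutions of the Einstein-Euler Equations for Relativistic Stars with General Pressure Laws and Large Data of Spherical Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Einstein-Euler equations govern self-gravitating perfect fluids in general relativity. We prove that their spherically symmetric Cauchy problem has an entropy solution for all Schwarzschild time, center included, for a general class of nonlinear pressure laws. The class contains the Oppenheimer-Volkoff law for neutron stars and the relativistic polytropes with exponent in $(1,2)$. The data need only have finite mass and satisfy $\sup 2m/r<1$; they may be large, unbounded, and contain vacuum. The solution is a vanishing viscosity limit, in which the metric is treated as a nonlocal radial potential. Its radial representation bounds the energy flux through small spheres. Combined with concave entropies that approximate the energy, this rules out mass concentration and null dust in the limit. Strong convergence follows from a reduction of Young measures with unbounded support, which uses wave packets in place of expansions of the entropy kernel.
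\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper deals with the global evolution of a spherical relativistic star past the formation of shocks. In units where the speed of light and $4\pi$ times the gravitational constant equal one, the Einstein-Euler equations (EEEs) read
\begin{equation}\label{EE}
\mathrm{Ric}(\mathbf g)-\tfrac12R(\mathbf g)\,\mathbf g=2\big((\rho+p)\,u\otimes u+p\,\mathbf g\big).
\end{equation}
Here $\mathbf g$ is the spacetime metric, $\rho\ge0$ the energy density, and $u$ the unit velocity. The pressure $p=p(\rho)$ belongs to $C^1([0,\infty))\cap C^\infty((0,\infty))$, with $p(0)=0$, and is subject to the following conditions:
\begin{itemize}
\item[(P1)] \emph{Causality and genuine nonlinearity}: for $\rho>0$,
\[
0<p'<1,\qquad (\rho+p)p''+2p'(1-p')>0 .
\]
\item[(P2)] \emph{Polytropic vacuum}: there are $\gamma\in(1,3)$ and $a_0,\vartheta>0$ such that, for $\rho\le1$,
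\[
p'(\rho)=a_0\rho^{\gamma-1}\big(1+\mathcal P(\rho)\big),\qquad |\mathcal P|+\rho|\mathcal P'|+\rho^2|\mathcal P''|\le C\rho^{\vartheta}.
\]
\item[(P3)] \emph{High densities}: $p'(\rho)$ has a limit in $(0,1)$ as $\rho\to\infty$, and $\rho|p''|+\rho^2|p'''|\le C$ for $\rho\ge1$.
\end{itemize}
Two basic stellar models satisfy (P1)--(P3). The first is the degenerate neutron gas of Oppenheimer-Volkoff \cite{OV}, for which $\gamma=\frac53$:
\[
\rho=K\int_0^xs^2\sqrt{1+s^2}\dd s,\qquad p=\frac K3\int_0^x\frac{s^4\dd s}{\sqrt{1+s^2}},\qquad p'=\frac{x^2}{3(1+x^2)} .
\]
The second is the relativistic polytrope $p=Kn^\gamma$, $\rho=n+\frac{p}{\gamma-1}$, with $\gamma\in(1,2)$. Laws of this kind, unlike $p=k^2\rho$, can support static stars of finite radius; see Makino \cite{Ma}.

In spherical symmetry and Schwarzschild coordinates,
\[
\mathbf g=-\kappa^2D\dd t^2+D^{-1}\dd r^2+r^2\mathbf g_{\mathbb S^2},\qquad D=1-\frac{2m}{r},
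\]
and $c:=\kappa D$ is the coordinate speed of light. Let $\tanh y$ be the radial velocity measured by the observers at constant $r$. We abbreviate $\ch=\cosh y$ and $\sh=\sinh y$, and set
\[
E=\rho\ch^2+p\sh^2,\qquad J=(\rho+p)\sh\ch,\qquad P=\rho\sh^2+p\ch^2 .
\]
Then $E-P=\rho-p$ and $EP-J^2=\rho p$, and \eqref{EE} becomes
\begin{equation}\label{sys}
\begin{cases}
\displaystyle m_r=r^2E,\qquad m_t=-r^2cJ,\qquad \kappa_r=\frac{r\kappa(E+P)}{D},\\[3mm]
\displaystyle \Big(\frac{r^2J}{D}\Big)_t+(r^2\kappa P)_r=\kappa\Big(2rp-\frac{m(E+P)}{D}\Big).
\end{cases}
\end{equation}
With $m(t,0)=0$ and $\kappa(t,\infty)=1$, the metric has the radial representation
\begin{equation}\label{rep}
m(t,r)=\int_0^rs^2E\dd s,\qquad \kappa(t,r)=\exp\Big(-\int_r^\infty\frac{s(E+P)}{D}\dd s\Big).
\end{equation}

Smooth solutions of EEEs can break down in finite time, through steepening (Rendall-St{\aa}hl \cite{RS}) or implosion (Guo-Had\v zi\'c-Jang \cite{GHJ}). It is therefore natural to ask whether \eqref{sys} has a global weak solution for large data. For a scalar field, the corresponding question was answered by Christodoulou \cite{Ch1}.

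Less is known for fluids. Groah-Temple \cite{GT} solved \eqref{sys} locally in time and away from the center. Burtscher-LeFloch \cite{BL} constructed solutions in Eddington-Finkelstein coordinates up to the formation of trapped spheres, for a class of data. Both works concern the law $p=k^2\rho$ and solutions of bounded variation without vacuum. A special two-phase law was studied by Christodoulou \cite{Ch2}.

Under torus symmetry, where there is no center, global foliations were obtained by LeFloch-Rendall \cite{LR}. Le Floch-LeFloch \cite{LL1,LL2,LL3} have developed a finite-energy theory in that setting, in which concentrations are recorded by a corrector stress tensor. Without gravity, large solutions of the relativistic Euler equations were constructed in one space dimension by Smoller-Temple \cite{ST} and Chen-Schrecker \cite{CS}. The latter treats bounded solutions with vacuum for general pressure laws.

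We answer the above question for all laws satisfying (P1)--(P3); see Theorem \ref{main}. We know of no earlier result in the literature that gives, for such stars, solutions for all time from general large data, allowing shocks, vacuum, and the center.

Our starting point is the work of Carrillo-Charles-Chen-Yuan \cite{CCCY} on the Euler-Riesz equations, which builds on \cite{CP,CHWY}. There, a radial representation of the nonlocal force yields estimates away from the origin, and these suffice for compensated compactness. Conservation of mass then upgrades local convergence to the global convergence required by the nonlocal term; see \cite[Lemmas 3.1 and 4.7]{CCCY}. We follow this plan, with \eqref{rep} in the role of the Riesz potential. Three new difficulties arise.

First, the nonlocal terms now multiply the flux, degenerate when $2m=r$, and generate quadratic sources. A barrier keeps $2m<r$ (Lemma \ref{metric}). The sources are absorbed by a weighted interaction estimate (Lemma \ref{higher}), in the spirit of Bony \cite{Bo} and Serre \cite{Se}.

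Second, the relativistic energy flux is no larger than the energy. The gain of integrability of the velocity, on which \cite{CP,CHWY,CCCY} rely, is thus unavailable, and the fluid might turn in the limit into matter moving at the speed of light (null dust). We exclude this with concave entropies $\eta_\xi$ that vanish on null dust and approximate the energy as $\xi\to\pm1$. The center is handled by the inequality $\int\kappa_r\dd r\le1$, whose analogues are familiar from \cite{Ch1,RRS}. It shows that little energy crosses suitably chosen small spheres (Lemma \ref{noconc}).

Third, the Young measure has unbounded support, and $\kappa$ may oscillate in time. Our reduction (Theorem \ref{reduction}) starts from the three-term identity of Lions-Perthame-Souganidis \cite{LPS} and Chen-LeFloch \cite{CL}; see also \cite{DiP,CS}, and \cite{LW,CP,CHLWW} for unbounded supports in the Newtonian case. We replace their fractional derivatives and kernel expansions by $L^2$ estimates for wave packets. Relativistic entropies for general laws have been studied in \cite{CS,LL4}, and we do not claim the entropies themselves as new.

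The paper is organized as follows. In \S\ref{S2}, we state the main theorem and set up the approximate problem. The entropies are analyzed in \S\ref{S3}, and the uniform estimates are derived in \S\ref{S4}. In \S\ref{S5}, we reduce the Young measure, and in \S\ref{S6} we pass to the limit. The appendix contains a div-curl lemma.

\section{Mathematical Problem, Main Theorem, and Approximate Solutions}\label{S2}

\subsection{Finite-mass entropy solutions}
The initial data are measurable functions $\rho_0\ge0$ and $y_0$ on $(0,\infty)$. They define $E_0$, $J_0$, $m_0$, and $D_0$ as above. We assume that
\begin{equation}\label{data}
M:=\int_0^\infty r^2E_0\dd r<\infty,\qquad D_*:=\frac12\inf_{r>0}D_0(r)>0 .
\end{equation}
That is, the total (ADM) mass is finite and the initial spheres are uniformly untrapped. Define
\[
n(\rho)=\rho\exp\Big(-\int_0^\rho\frac{p(s)\dd s}{s(s+p(s))}\Big),\qquad\text{so that}\quad \frac{n'}{n}=\frac1{\rho+p}.
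\]

\begin{definition}\label{def}
A pair of measurable real-valued functions $(\rho,y)$ on $(0,\infty)^2$, with $\rho\ge0$, is a finite-mass entropy solution of \eqref{sys} with data $(\rho_0,y_0)$ if the following hold, with $m$ and $\kappa$ given by \eqref{rep}:
\begin{enumerate}
\item[(a)] $\int_0^\infty r^2E\dd r=M$ for a.e. $t$. For all $T,R>0$, $D$ has a positive essential lower bound on $(0,T)\times(R,\infty)$, and $r^2E/D\in L^\infty(0,T;L^1(0,R))$.
\item[(b)] For every $\varphi\in C^1_{\rm c}([0,\infty)\times[0,\infty))$,
\begin{align}
&\iint r^2(E\varphi_t+cJ\varphi_r)\dd r\dd t+\int r^2E_0\,\varphi(0,r)\dd r=0,\label{w1}\\
&\iint\Big\{\frac{r^2J}{D}\varphi_t+r^2\kappa P\varphi_r+\kappa\Big(2rp-\frac{m(E+P)}{D}\Big)\varphi\Big\}\dd r\dd t\nonumber\\
&\hspace{45mm}+\int\frac{r^2J_0}{D_0}\varphi(0,r)\dd r=0.\label{w2}
\end{align}
\item[(c)] For every such $\varphi\ge0$,
\begin{equation}\label{w3}
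\iint\frac{r^2n}{\sqrt D}\big(\varphi_t\ch+c\,\varphi_r\sh\big)\dd r\dd t+\int\frac{r^2n(\rho_0)\cosh y_0}{\sqrt{D_0}}\varphi(0,r)\dd r\le0 .
\end{equation}
\end{enumerate}
\end{definition}

The test functions need not vanish at the center. The integrals converge by (a), the bound $2m<r$, and the following consequence of \eqref{rep}:
\begin{equation}\label{flux}
\int_0^\infty\frac{r\kappa(E+P)}{D}\dd r=\int_0^\infty\kappa_r\dd r\le1 .
\end{equation}

Equation \eqref{w1} is equivalent to $m_t=-r^2cJ$ with $m|_{t=0}=m_0$. Write $e^{\mu}=\kappa\sqrt D$ and $e^{-\lambda}=\sqrt D$. The first line of \eqref{sys} gives $c\mu_r=\kappa(rP+m/r^2)$ and $\lambda_t/c=-rJ/D$. Substitution shows that, for $r>0$, \eqref{w2} is the remaining (angular) Einstein equation in divergence form:
\[
(c\mu_r)_r-(\lambda_t/c)_t+c_r/r=2\kappa p .
\]
Finally, \eqref{w3} is the entropy condition $\mathrm{div}_{\mathbf g}(nu)\ge0$ for a barotropic fluid whose energy and momentum are conserved.

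\subsection{Main result}

\begin{theorem}[Existence of Global Spherically Symmetric Solutions of EEEs]\label{main}
Let $p$ satisfy {\rm(P1)--(P3)}, and let $(\rho_0,y_0)$ satisfy \eqref{data}. Then \eqref{sys} has a global finite-mass entropy solution in the sense of Definition {\rm\ref{def}}. For a.e. $t>0$ and all $r>0$, it satisfies
\begin{equation}\label{bounds}
1-\frac{2m(t,r)}{r}\ge D_*e^{-t/r},\qquad \exp\Big(-\frac{2Me^{t/r}}{D_*r}\Big)\le\kappa(t,r)\le1 .
\end{equation}
\end{theorem}

\begin{remark}
For a.e. $t$, the whole mass $M$ is carried by a fluid with integrable density and speed less than one. No thin shell, null dust, or corrector stress is needed. Moreover, $|m_t|\le m_r$. Hence, if $\rho_0=0$ for $r>R$, the metric is the Schwarzschild metric of mass $M$ for $r>R+t$.
\end{remark}

\begin{remark}
We do not claim uniqueness, nor regularity at $r=0$, where $\kappa$ may tend to zero. Schwarzschild coordinates do not enter trapped regions. The theorem is thus compatible with the formation of black holes and naked singularities, and makes no assertion about cosmic censorship.
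\end{remark}

\subsection{Approximate equations}
Let $U=(E,J)$ and $\Cone=\{|J|<E\}$. We have $J^2=(E+p)(E-\rho)$. For fixed $E$, the right-hand side decreases from $E^2$ to $0$ on $0\le\rho\le E$, with slope at most $-(1-\sup p')E$. Hence $(\rho,y)\mapsto U$ is a diffeomorphism of $(0,\infty)\times\R$ onto $\Cone$. Moreover, $\rho$ and $F(U):=(J,P)$ extend to Lipschitz functions on $\overline\Cone$, with $\rho=0$ on $\partial\Cone$. The origin is the vacuum, and the other points of $\partial\Cone$ represent null dust.

The equations for $m_r$ and $\kappa_r$ give
\begin{equation}\label{cr}
D_r=\frac{2m}{r^2}-2rE,\qquad (r^2c)_r=2rc+2\kappa m-\kappa r^3(\rho-p).
\end{equation}
For smooth solutions, the last equation in \eqref{sys} is equivalent to
\[
(r^2J)_t+(r^2cP)_r=G:=2rcp-\kappa m(\rho-p)-2\kappa r^3\rho p .
\]

For $\delta\in(0,\frac14)$, let $I_\delta=[\delta,\delta^{-1}]$ and $Q_\delta=[0,\delta^{-1}]\times I_\delta$. Choose $\zeta\in C_{\rm c}^\infty((\delta,\delta^{-1}))$ with $0\le\zeta\le1$ and $\zeta=1$ on $I_{2\delta}$. The approximate problem on $Q_\delta$ is
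\begin{equation}\label{app}
\begin{cases}
(r^2U)_t+\big(r^2\zeta cF(U)\big)_r=(0,\zeta G)+\eps(r^2U_r)_r,\\[1mm]
\displaystyle m=\int_\delta^rs^2E\dd s,\qquad\kappa=\exp\Big(-\int_r^{1/\delta}\frac{s(E+P)}{D}\dd s\Big),\\[3mm]
U_r|_{\partial I_\delta}=0,\qquad U|_{t=0}=U_0^\delta .
\end{cases}
\end{equation}
To define $U_0^\delta$, mollify $U_0\mathbf 1_{I_{2\delta}}$ and add a small positive constant to the first component. This can be done so that $U_0^\delta$ is $\Cone$-valued, is constant near $\partial I_\delta$, and satisfies
\[
\|r^2(U_0^\delta-U_0\mathbf 1_{I_{2\delta}})\|_{L^1(I_\delta)}\le\tfrac12D_*\delta .
\]
Then $D\ge D_*$ at $t=0$. The mass $M_\delta=m(t,\delta^{-1})$ is independent of $t$, with $M_\delta\le M+1$ and $M_\delta\to M$. The identities \eqref{cr} remain valid for \eqref{app}.

\section{Estimates of the Entropies and Their Kernels}\label{S3}

In this section, $C$ depends only on the pressure law, and $a\asymp b$ means $C^{-1}b\le a\le Cb$.

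\subsection{Acoustic variables}
Set
\[
\sigma=\sqrt{p'},\qquad h=\int_0^\rho\frac{\sigma(s)\dd s}{s+p(s)},\qquad w_\pm=h\pm y,\qquad z=\frac{n^2\sigma}{\rho+p}.
\]
We use $h\in[0,\infty)$ as the density variable, and write $\hat h=\min\{h,1\}$. Then $\rho_h=\frac{\rho+p}\sigma$, $n_h=\frac n\sigma$, and $\sigma_h=\frac{(\rho+p)p''}{2p'}$. By (P1),
\[
g:=\frac{z_h}{2z}=\frac{1-\sigma^2+\sigma_h}{2\sigma}>0 .
\]

Let $d=\frac{\gamma+1}{2(\gamma-1)}$, so that $d>1$. By (P2), the functions $\frac h\sigma-\frac2{\gamma-1}$, $\sigma_h-\frac{\gamma-1}2$, $\sigma^2$, and their images under $\rho\partial_\rho$ are $O(\rho^{\min\{\vartheta,\gamma-1\}})$ as $\rho\to0$. Hence $hg\to d$ as $h\to0$, $(hg)_h$ is integrable near $0$, and
\[
\sigma\asymp h,\qquad n\asymp\rho\asymp h^{2d-1},\qquad z\asymp h^{2d}\qquad\text{for }h\le1 .
\]
For $h\ge1$, (P3) shows that $g$ and $g_h$ are bounded, that $\sigma$ and $p/\rho$ have positive lower bounds, and that $h\le C\log(2+\rho)$. Thus, for some $\beta\in(\frac12,1)$ and all $h>0$,
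\begin{gather}
g\le\frac C{\hat h},\qquad|g_h|\le\frac C{\hat h^2},\qquad\int_0^h|(hg)_h|\le C(1+h)^2,\label{g}\\
n\le\min\{\rho,C\rho^\beta\},\qquad\rho\le C(1+p),\qquad n\mathcal B\le C(1+\rho),\label{n}
\end{gather}
where $\mathcal B(h):=(1+h)^2\hat h^{-d}$.

\subsection{Entropy kernels}
For $\xi\in\mathbb C$, consider
\begin{equation}\label{ode}
\partial_h\phi_\pm=\pm\xi\phi_\pm-g(\phi_\pm-\phi_\mp),\qquad\phi_\pm(0,\xi)=1 .
\end{equation}
This is the Laplace transform of a telegraph process with switching rate $g$; compare Kac \cite{Ka}.

\begin{lemma}[Kernel Estimates]\label{kernel}
Problem \eqref{ode} has a unique solution continuous up to $h=0$. For $h>0$,
\[
\phi_\pm(h,\xi)=\int e^{\xi x}\chi_\pm(h,x)\dd x .
\]
Here $\chi_\pm(h,\cdot)$ are probability densities, jointly continuous in $(h,x)$, vanishing for $|x|\ge h$, and $\chi_-(h,x)=\chi_+(h,-x)$. Moreover:
\begin{enumerate}
\item[(a)] $\chi_\pm\le C/\hat h$, and $\chi:=\frac12(\chi_++\chi_-)>0$ for $|x|<h$. The quotients $\chi_\mp(h,x)/(x\mp h)$, set equal to zero for $|x|\ge h$, are continuous in $x$ and bounded by $C/\hat h^2$.
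\item[(b)] For $\omega>0$, let $\phi=\phi_+(h,i\omega)=\overline{\phi_-(h,i\omega)}$ and
\[
\mathcal R=\omega\,\partial_\omega\phi-i\omega h\phi+d\,\phi-hg\bar\phi .
\]
Then $|\phi|\le C(1+\omega\hat h)^{-d}$ and $|\mathcal R|\le C\mathcal B\omega^{-d}$. For fixed $h>0$,
\[
\liminf_{\omega\to\infty}\omega^d|\phi|>0,\qquad\lim_{\omega\to\infty}\omega^d\mathcal R=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
There are four steps.

\smallskip
1. With $a=\frac12(\phi_++\phi_-)$ and $b=\frac12(\phi_+-\phi_-)$, problem \eqref{ode} is equivalent to
\begin{equation}\label{volt}
a=1+\xi\int_0^hb,\qquad b=\frac\xi{z}\int_0^hza .
\end{equation}
Since $z$ increases, this system is uniquely solvable by iteration, and the series is dominated by that of $e^{|\xi|h}$. For $h_0>0$, solve
\begin{equation}\label{tel}
\partial_h\chi_\pm\pm\partial_x\chi_\pm=g(\chi_\mp-\chi_\pm)
\end{equation}
for $h\ge h_0$, with Dirac masses at $x=0$ as data. As $g>0$, the solutions are probability measures supported in $[-h,h]$. Their Laplace transforms solve \eqref{volt} with lower limit $h_0$, and so converge to $\phi_\pm$ as $h_0\to0$. This gives $\chi_\pm$ as probability measures on $[-h,h]$ that solve \eqref{tel} and have the stated symmetry.

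\smallskip
2. Let $\mathcal L\psi=\psi_h-i\omega\psi+g(\psi-\bar\psi)$, so that $\mathcal L\phi=0$. Denote by $S(h,h')$ the real-linear solution operator of $\mathcal L\psi=0$. Since $\partial_h|\psi|^2=-4g(\operatorname{Im}\psi)^2$, the function $|\psi|$ is nonincreasing and $z|\psi|$ is nondecreasing.

Fix $C_1\ge1$ with $g\le C_1/\hat h$. For $\omega\ge C_1$ and $h\ge C_1/\omega$, the function $v=\sqrt z\,(\psi+\frac g{2i\omega}\bar\psi)$ satisfies
\[
|v|\asymp\sqrt z|\psi|,\qquad v_h=i\omega v+\frac{\sqrt z}{2i\omega}(g_h\bar\psi+g^2\psi).
\]
By \eqref{g} and the Gr\"onwall inequality, for $C_1/\omega\le h'\le h\le H$,
\begin{equation}\label{wkb}
\psi(h)=\sqrt{\frac{z(h')}{z(h)}}\Big(e^{i\omega(h-h')}\psi(h')+O\Big(\frac{|\psi(h')|}{\omega h'}\Big)\Big),
\end{equation}
and the values of $\sqrt z|\psi|$ at $h$ and $h'$ are comparable. The constants here depend on $H$. Take $H=1$, and use the monotonicity of $|\psi|$ outside $[C_1/\omega,1]$. This gives
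\begin{equation}\label{prop}
\|S(h,h')\|\le C\Big(\frac{1+\omega\hat h'}{1+\omega\hat h}\Big)^d\qquad\text{for all }0<h'\le h,\ \omega>0,
\end{equation}
and hence the upper bound for $\phi$.

By Step 1, $|\phi-1|\le\omega h$, so that $|\phi|\ge\frac12$ at $h=\frac1{2\omega}$. The monotonicity of $z|\phi|$ gives $|\phi|\ge C^{-1}$ at $h=C_1/\omega$. The comparability above now yields the lower bound in (b).

\smallskip
3. Differentiating $\mathcal L\phi=0$, we find
\[
\mathcal L(\omega\partial_\omega\phi-h\partial_h\phi)=(hg)_h(\phi-\bar\phi).
\]
Since $\mathcal R=\omega\partial_\omega\phi-h\partial_h\phi-(hg-d)\phi$, it follows that $\mathcal L\mathcal R=-(hg)_h\bar\phi$. Also, $\mathcal R\to0$ as $h\to0$, because $|\partial_\omega\phi|\le h$. Thus
\[
\mathcal R(h)=-\int_0^h(hg)_h(h')\,S(h,h')\bar\phi(h')\dd h' .
\]
The bound for $\mathcal R$ follows from \eqref{g} and \eqref{prop}.

Now fix $h$ and $h_1\in(0,h)$. For $h'\in[h_1,h]$, two applications of \eqref{wkb} give
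\[
S(h,h')\bar\phi(h')=\sqrt{z(h_1)/z(h)}\;e^{i\omega(h+h_1-2h')}\bar\phi(h_1)+O(\omega^{-d-1}).
\]
By the Riemann-Lebesgue lemma, $[h_1,h]$ contributes $o(\omega^{-d})$ to $\mathcal R$. The interval $(0,h_1)$ contributes at most $C(\omega\hat h)^{-d}\int_0^{h_1}|(hg)_h|$. Letting $h_1\to0$ proves (b).

\smallskip
4. Since $d>1$, Fourier inversion shows that $\chi_\pm$ are jointly continuous and bounded by $C/\hat h$. Integration of \eqref{tel} gives, for $0<h_1<h$,
\begin{equation}\label{renew}
\begin{split}
z(h)\chi_\pm(h,x)={}&z(h_1)\chi_\pm\big(h_1,x\mp(h-h_1)\big)\\
&+\int_{h_1}^h\chi\big(h',x\mp(h-h')\big)z_h(h')\dd h' .
\end{split}
\end{equation}
Suppose that $\chi(h,x)=0$. Applying \eqref{renew} twice shows that $\chi(h',x')=0$ whenever $h'>0$ and $|x'-x|\le h-h'$. If $|x|<h$, this region contains the whole support of $\chi(h',\cdot)$ for small $h'$, which is impossible.

Finally, let $0<h-x<\hat h$, and take $h_1=\frac{h+x}2$ in \eqref{renew} for $\chi_-$. The first term vanishes, so that $\chi_-\le C(h-x)/\hat h^2$. Since $\chi(h,h)=0$, we also obtain $\chi_-=o(h-x)$ as $x\to h$. The range $h-x\ge\hat h$ is immediate, and $\chi_+$ is treated by symmetry.
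\end{proof}

\subsection{Entropy pairs}
Let $A=\frac n2(\phi_++\phi_-)$ and $B=\frac{n\sigma}2(\phi_+-\phi_-)$. They are even and odd in $\xi$, respectively, and \eqref{ode} becomes
\begin{equation}\label{AB}
\sigma A_h=A+\xi B,\qquad B_h=\sigma(\xi A+B).
\end{equation}
Define
\begin{equation}\label{eta}
\begin{aligned}
\eta_\xi&=e^{\xi y}(A\ch+B\sh)=\frac n2e^{\xi y}\sum_\pm\phi_\pm\,(\ch\pm\sigma\sh),\\
q_\xi&=e^{\xi y}(A\sh+B\ch)=\frac n2e^{\xi y}\sum_\pm\phi_\pm\,(\sh\pm\sigma\ch).
\end{aligned}
\end{equation}
By uniqueness, $(A,B)=(n,0)$ for $\xi=0$, and $(A,B)=(\rho,\pm p)$ for $\xi=\pm1$. Therefore,
\[
(\eta_0,q_0)=(n\ch,\,n\sh),\qquad(\eta_{\pm1},q_{\pm1})=(E\pm J,\,J\pm P).
\]
We shall also use
\begin{equation}\label{Gamma}
\Gamma_\xi:=\eta_\xi P-q_\xi J=\frac12\sum_\pm e^{(\xi\pm1)y}(Ap\mp B\rho).
\end{equation}
Below, $\nabla$ denotes the gradient in $U$.

\begin{lemma}[Entropy Balance]\label{balance}
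We have $\nabla q_\xi=\nabla\eta_\xi\nabla F$, and
\begin{equation}\label{hess}
\nabla^2\eta_\xi=\frac{\xi^2-1}2\,ne^{\xi y}\sum_\pm\phi_\pm\,(\ch\pm\sigma\sh)(\mathrm dw_\pm)^2 .
\end{equation}
Set $\mathcal D_\xi=-\nabla^2\eta_\xi(U_r,U_r)$. Smooth $\Cone$-valued solutions of \eqref{app} satisfy
\begin{equation}\label{bal}
\begin{split}
(r^2\eta_\xi)_t+\big(r^2(\zeta cq_\xi-\eps\partial_r\eta_\xi)\big)_r
={}&\eps r^2\mathcal D_\xi+\zeta\Sigma_\xi\\
&+\zeta'r^2c\,(q_\xi-\nabla\eta_\xi\cdot F),
\end{split}
\end{equation}
where
\begin{equation}\label{Sigma}
\begin{aligned}
\Sigma_\xi&=\frac12\sum_\pm(1\mp\xi)e^{(\xi\pm1)y}Z_\pm,\\
Z_\pm&=2rcB+\kappa m(B\pm A)\pm\kappa r^3(Ap\mp B\rho).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha_1=\sigma^{-1}\ch\dd h+\sh\dd y$ and $\alpha_2=\sigma\sh\dd h+\ch\dd y$. By \eqref{AB},
\begin{equation}\label{deta}
\mathrm d\eta_\xi=e^{\xi y}\big((A+\xi B)\alpha_1+(\xi A+B)\alpha_2\big).
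\end{equation}
The same formula, with $\ch$ and $\sh$ interchanged, gives $\mathrm dq_\xi$. Hence
\[
(\mathrm d\eta_\xi,\mathrm dq_\xi)=\sum_\pm\ell_\pm(\mathrm d\eta_{\pm1},\mathrm dq_{\pm1}),\qquad\ell_\pm=\frac{(1\pm\xi)(A\pm B)e^{(\xi\mp1)y}}{2(\rho+p)},
\]
which proves the first assertion. Since $\eta_{\pm1}$ are linear in $U$, we have $\nabla^2\eta_\xi=\sum_\pm\mathrm d\ell_\pm\,\mathrm d\eta_{\pm1}$. Then \eqref{hess} follows from
\begin{align*}
\mathrm d\ell_\pm&=\pm\frac{(\xi^2-1)e^{(\xi\mp1)y}}{2(\rho+p)}\Big(\big(\tfrac B\sigma\pm\sigma A\big)\dd h+(A\pm B)\dd y\Big),\\
\mathrm d\eta_{\pm1}&=(\rho+p)e^{\pm y}(\alpha_1\pm\alpha_2).
\end{align*}
Multiplying \eqref{app} by $\nabla\eta_\xi$ gives \eqref{bal} with
\[
\Sigma_\xi=(r^2c)_r(q_\xi-\nabla\eta_\xi\cdot F)+G\,\partial_J\eta_\xi .
\]
From the formula for $\ell_\pm$,
\begin{align*}
q_\xi-\nabla\eta_\xi\cdot F&=\frac{e^{\xi y}}{\rho+p}\big((Ap-\xi B\rho)\sh+(B\rho-\xi Ap)\ch\big),\\
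\partial_J\eta_\xi&=\frac{e^{\xi y}}{\rho+p}\big((\xi A+B)\ch-(A+\xi B)\sh\big).
\end{align*}
Inserting \eqref{cr} and collecting the coefficients of $2rc$, $\kappa m$, and $\kappa r^3$ yields \eqref{Sigma}.
\end{proof}

\begin{lemma}[Concave Entropies]\label{real}
There is $k\in(0,1)$ such that $\sigma\le k$ and $p\le k\sigma\rho$. For $\xi\in[0,1]$,
\begin{equation}\label{gap}
0\le B\le A\le n^{1-\xi}\rho^\xi\le\rho,\qquad Ap-B\rho\ge C^{-1}(1-\xi)Ap .
\end{equation}
Consequently, for $\xi\in[-1,1]$, both terms in \eqref{Gamma} are nonnegative, $\mathcal D_\xi\ge0$, and
\begin{equation}\label{sub}
|q_\xi|\le\eta_\xi\le4E\big(ne^{-|y|}/\rho\big)^{1-|\xi|}\le4E .
\end{equation}
For $|\xi|<1$, $\eta_\xi$ and $q_\xi$ extend continuously by zero to $\partial\Cone$, and $\eta_\xi=o(E)$ as $E\to\infty$.
\end{lemma}

\begin{proof}
We have $\rho-p/\sigma=n\phi_-(h,1)>0$. Thus $\sigma$ and $\frac p{\sigma\rho}$ are less than one, and so are their limits at $0$ and $\infty$. This gives $k$. The first chain in \eqref{gap} follows from \eqref{volt}, $\phi_\pm>0$, and the Jensen inequality
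\[
\int e^{\xi x}\chi\dd x\le\Big(\int e^x\chi\dd x\Big)^\xi=(\rho/n)^\xi .
\]

By \eqref{AB}, $\pi_\xi:=B/A$ satisfies $\sigma\partial_h\pi_\xi=\sigma^2(\xi+\pi_\xi)-\pi_\xi(1+\xi\pi_\xi)$. Note that $\pi_1=p/\rho\le C\sigma^2$. With $\mathsf k=1-\sigma^2+\xi(\pi_\xi+\pi_1)\in[0,3]$, we obtain
\begin{align*}
(\sigma\partial_h+\mathsf k)(\pi_1-\pi_\xi)&=(1-\xi)(\sigma^2-\pi_1^2)\ge(1-\xi)(1-k^2)\sigma^2,\\
(\sigma\partial_h+\mathsf k)\pi_1&\le2\sigma^2+3\pi_1\le C\sigma^2 .
\end{align*}
For large $C$, the function $\pi_1-\pi_\xi-C^{-1}(1-\xi)\pi_1$ is therefore nondecreasing wherever it is negative. It vanishes at $h=0$, so it is nonnegative. This proves \eqref{gap}.

The remaining assertions follow from \eqref{n}, \eqref{hess}, and $\frac14\rho e^{2|y|}\le E\le\rho e^{2|y|}$.
\end{proof}

\begin{lemma}[Riemann Invariants]\label{riem}
Let $\lambda_\pm=\frac{\sh\pm\sigma\ch}{\ch\pm\sigma\sh}$. Then $\nabla w_\pm\nabla F=\lambda_\pm\nabla w_\pm$, and
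\[
|\nabla w_\pm\cdot F|+\rho|\partial_Jw_\pm|\le C,\qquad\pm(\lambda_\pm E-J)\ge\tfrac{1-k}2\sigma\rho .
\]
On $\{w_+\le N,\ w_-\le N\}$, we have $-\nabla^2w_\pm\le C_Nh^{-1}(\mathrm dw_\pm)^2$.
\end{lemma}

\begin{proof}
Write $\partial_\pm=\partial/\partial w_\pm$. Formula \eqref{deta} and its analogue for $q_\xi$, with $\xi=\pm1$, give
\[
\partial_\pm F=\lambda_\pm\partial_\pm U,\qquad\partial_\pm U=e_\pm(1,\lambda_\pm),\qquad e_\pm=\frac{\rho+p}{2\sigma}(\ch\pm\sigma\sh)^2 .
\]
Hence $\nabla w_\pm=\pm\frac{(-\lambda_\mp,1)}{e_\pm(\lambda_+-\lambda_-)}$. The first assertions follow from
\begin{gather*}
\nabla w_\pm\cdot F=\frac{\sigma\rho\sh\pm p\ch}{(\rho+p)(\ch\pm\sigma\sh)},\qquad
\partial_Jw_\pm=\frac{\pm\ch-\sigma\sh}{(\rho+p)(\ch\pm\sigma\sh)},\\
\pm(\lambda_\pm E-J)=\frac{\sigma\rho\ch\mp p\sh}{\ch\pm\sigma\sh}.
\end{gather*}
For $i,j\in\{+,-\}$,
\[
\nabla^2w_+(\partial_iU,\partial_jU)=-\nabla w_+\cdot\partial_i\partial_jU=-\mathbf 1_{\{j=+\}}\partial_i\log e_+-\frac{e_j\,\partial_i\lambda_j}{e_+(\lambda_+-\lambda_-)} .
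\]
On the given set, $h,|y|\le N$, and $\lambda_+-\lambda_-$ is comparable to $h$. All these coefficients are thus bounded by $C_N/h$. The one with $i=j=-$ is at least $(C_Nh)^{-1}$, since
\[
-\partial_-\lambda_-=\frac{(1-\lambda_-^2)\,\sigma g}{1-\sigma^2}\ge C_N^{-1}.
\]
The Young inequality gives the bound for $w_+$. The bound for $w_-$ follows by the symmetry $y\mapsto-y$.
\end{proof}

\section{Uniform Estimates of the Viscous Approximations}\label{S4}

\subsection{Estimates on the nonlocal metric}

\begin{lemma}[Bounds on the Metric]\label{metric}
Every smooth $\Cone$-valued solution of \eqref{app} with $D>0$ satisfies \eqref{bounds}, with $M_\delta$ in place of $M$, and
\begin{equation}\label{flux2}
\int_{I_\delta}rcE\dd r\le1 .
\end{equation}
\end{lemma}

\begin{proof}
Integrating the first equation of \eqref{app} gives
\begin{equation}\label{mt}
m_t=-r^2\zeta cJ+\eps r^2E_r=-r^2\zeta cJ+\eps\Big(m_{rr}-\frac2rm_r\Big).
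\end{equation}
Since $c\le D$ and $|J|\le E$, the function $v=r-2m$ satisfies
\[
v_t\ge\eps v_{rr}-\frac vr(1-v_r).
\]
For $\tau>0$, let $\underline v=D_*re^{-(t+\tau)/r}$. It is increasing and convex in $r$, and $\underline v_t=-\underline v/r$. We have $v>\underline v$ at $t=0$, and also on $\partial I_\delta$, where $v$ does not depend on $t$. At a first contact point, we would have $v_r>0$, $v_{rr}\ge0$, and $v_t\le-v/r$. This contradicts the inequality above.

Letting $\tau\to0$ gives the bound for $D$. The bound for $\kappa$ follows from $P\le E$, and \eqref{flux2} follows from $rcE\le\kappa_r$.
\end{proof}

\subsection{Existence of the approximate solutions}
The next proof combines the invariant regions of Chueh-Conley-Smoller \cite{CCS} with a correction by the mass function.

\begin{lemma}[Approximate Solutions]\label{exist}
For each $\delta$, there is $\eps=\eps(\delta)>0$ such that \eqref{app} has a smooth $\Cone$-valued solution $U^\delta$ on $Q_\delta$, with $D>0$ and
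\begin{equation}\label{visc}
\big\|\eps(1+E)\,\partial_r\eta_\xi\big\|_{L^2(Q_\delta)}\le(1+|\xi|)\,\delta\qquad\text{for all }\xi\in[-1,1]\cup i\R .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\delta$. Constants $C_\delta$ do not depend on $\eps$. We proceed in three steps.

\smallskip
1. Problem \eqref{app} is semilinear parabolic. By the contraction principle for its Duhamel formula, it has a local smooth solution. This solution can be continued as long as $U$ stays in a compact subset of $\Cone$ and $D$ stays bounded away from zero. The second condition holds by Lemma \ref{metric}, which also gives $c\ge C_\delta^{-1}$.

Choose $\tilde\zeta\in C^\infty_{\rm c}((\delta,\delta^{-1}))$ with $0\le\tilde\zeta\le1$ and $\tilde\zeta=1$ on the support of $\zeta$. Set
\[
\tilde m=\int_\delta^r\tilde\zeta s^2E\dd s,\qquad\mathcal L_\pm=\partial_t+\zeta c\lambda_\pm\partial_r-\eps r^{-2}\partial_r(r^2\partial_r).
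\]
By \eqref{cr}, \eqref{app}, and Lemma \ref{riem},
\begin{align*}
\mathcal L_\pm w_\pm&\le C_\delta(1+\zeta\rho)-\eps\nabla^2w_\pm(U_r,U_r),\\
\pm\mathcal L_\pm\tilde m&=\pm\zeta cr^2(\lambda_\pm E-J)+O(\eps C_\delta\|E\|_\infty)\ge C_\delta^{-1}\zeta\sigma\rho-\eps C_\delta\|E\|_\infty .
\end{align*}
Since $\sigma$ is bounded below for $\rho\ge1$, we can choose $L=L(\delta)$ so that $H_\pm=w_\pm\mp L\tilde m$ satisfy
\[
\mathcal L_\pm H_\pm\le C_\delta+\eps C_\delta\|E\|_\infty-\eps\nabla^2w_\pm(U_r,U_r).
\]

Let $N=\max w_\pm|_{t=0}+2LM_\delta+(C_\delta+1)\delta^{-1}+1$, and consider a time interval on which $w_\pm\le N$. Note that $\partial_rH_\pm=0$ on $\partial I_\delta$. Hence, at any spatial maximum of $H_\pm$, we have $\partial_rH_\pm=0$ and $\partial_r^2H_\pm\le0$. In particular, $|\partial_rw_\pm|\le Lr^2E$ there. Since $E^2/h$ is bounded on $\{w_\pm\le N\}$, Lemma \ref{riem} yields
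\[
\frac{\mathrm d}{\mathrm dt}\max_rH_\pm\le C_\delta+\eps\,C(\delta,N).
\]
If $\eps\,C(\delta,N)\le1$, this implies $w_\pm\le N-1$ for $t\le\delta^{-1}$. By continuity, $h,|y|\le N$ as long as the solution exists in $Q_\delta$.

\smallskip
2. It remains to bound $E$ from below, and here the constants may depend on $\eps$. Since $F$ is Lipschitz, the Duhamel formula and the $t^{-1/2}$ gradient bound for the Neumann semigroup give a bound for $\|U_r\|_\infty$. Multiplying the first equation by $E^{-3}$ and using $|J|\le E$, we find
\[
\frac{\mathrm d}{\mathrm dt}\int r^2E^{-2}\dd r\le\frac C\eps\int r^2E^{-2}\dd r .
\]
A bound for $\int E^{-2}$ and a Lipschitz bound together give a positive lower bound for $E$. Thus the solution exists on $Q_\delta$.

\smallskip
3. Integrate \eqref{bal} with $\xi=0$ over $Q_\delta$. The sources are bounded by Step 1, so that \eqref{hess} gives
\[
\eps\iint_{Q_\delta}n\,(h_r^2+y_r^2)\le C_\delta .
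\]
Hence $\eps\rho y_r\to0$ and $\eps E_r\mathbf 1_{\{E\ge\tau\}}\to0$ in $L^2(Q_\delta)$ as $\eps\to0$, for each $\tau>0$. Following \cite{LPS}, we multiply the first equation by $\min\{E,\tau\}$. This gives
\[
\eps^2\iint_{\{E<\tau\}}E_r^2\le C_\delta(\eps\tau+\tau^2).
\]
Therefore, $\eps E_r\to0$ in $L^2(Q_\delta)$.

For the values of $\xi$ in \eqref{visc}, $|A|,|B|\le\rho$. By \eqref{deta} and $\partial E/\partial\rho\ge1$,
\[
|\partial_r\eta_\xi|\le C_\delta(1+|\xi|)(|\rho_r|+\rho|y_r|)\le C_\delta(1+|\xi|)(|E_r|+\rho|y_r|).
\]
Since $E\le C_\delta$, \eqref{visc} holds when $\eps$ is small.
\end{proof}

From now on, $\eps=\eps(\delta)$. A \emph{viscous remainder} is a finite sum of terms bounded, on compact subsets of $[0,\infty)\times(0,\infty)$, by $C\eps(1+E)|\partial_r\eta_\xi|$ with $\xi$ as in \eqref{visc}. Such terms tend to zero in $L^2_{\rm loc}$ as $\delta\to0$. Since $\eta_{\pm1}=E\pm J$, the quantity $\eps(1+E)|U_r|$ is one of them. On any compact set, we take $\delta$ so small that $\zeta=1$ there.

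\subsection{Higher integrability}

\begin{lemma}[Local Interaction Estimate]\label{higher}
For each $K=[0,T]\times[r_1,r_2]$ with $r_1>0$, there is $C_K$ such that, for all small $\delta$ and all $\xi\in[-1,1]$,
\[
\iint_K\big(\rho p+\Gamma_\xi+\eps\mathcal D_\xi\big)\dd r\dd t\le C_K .
\]
\end{lemma}

\begin{proof}
Choose $\varphi,\tilde\varphi\in C_{\rm c}^\infty((0,\infty);[0,1])$ with $\varphi=1$ on $[r_1,r_2]$ and $\tilde\varphi=1$ near the support of $\varphi$. On their supports, $\kappa$ and $c$ have positive lower bounds for $t\le T$, by Lemma \ref{metric}.

Test the second equation of \eqref{app} with $\tilde\varphi$. Apart from the term $-2\kappa r^3\rho p$ in $G$, every term is controlled by the mass or is a viscous remainder. Hence
\[
\int_0^T\!\!\int\tilde\varphi\,(\rho p+|G|)\dd r\dd t\le C_K .
\]

Next, let $\Psi=\int_0^r\tilde\varphi s^2J\dd s$, so that $|\Psi|\le M+1$. On the support of $\varphi$,
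\begin{gather*}
\Psi_r=r^2J,\qquad\Psi_t=-r^2cP+\eps r^2J_r+\mathcal A,\\
\mathcal A=\int_0^r\big(\tilde\varphi's^2(cP-\eps J_r)+\tilde\varphi G\big)\dd s .
\end{gather*}
By the previous estimate, $\int_0^T\sup_r|\mathcal A|\dd t\le C_K$. Multiply \eqref{bal} by $\varphi e^{-L\Psi}$ and use \eqref{Gamma}. Up to integrals of viscous remainders,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\varphi e^{-L\Psi}r^2\eta_\xi\dd r
={}&\int\varphi e^{-L\Psi}\big(\eps r^2\mathcal D_\xi+Lr^4c\,\Gamma_\xi+\Sigma_\xi-Lr^2\eta_\xi\mathcal A\big)\dd r\\
&+\int\varphi'e^{-L\Psi}r^2cq_\xi\dd r .
\end{align*}
By \eqref{Sigma} and Lemma \ref{real}, $|\Sigma_\xi|\le C_2(E+\Gamma_\xi)$ on the support of $\varphi$, with $C_2$ independent of $\xi$ and $\delta$. Fix $L$ so that $Lr^4c\ge C_2+1$ there. The result follows by integrating in $t$ and using $|q_\xi|\le\eta_\xi\le4E$.
\end{proof}

\subsection{Exclusion of concentration and null dust}
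Extend $(U^\delta,c^\delta)$ by $(0,1)$ outside $Q_\delta$. This family is bounded in $L^1_{\rm loc}((0,\infty)^2)$. By the fundamental theorem on Young measures \cite{Ba}, a subsequence generates probability measures $\nu_{t,r}$ on $\overline\Cone\times[0,1]$, whose averages we denote by $\av\cdot$. This means the following for every continuous function $\Phi$. If $\Phi(U^\delta,c^\delta)$ is locally equi-integrable, it converges weakly to $\av\Phi$. If $\Phi\ge0$, then $\iint\varphi\av\Phi\le\liminf\iint\varphi\,\Phi(U^\delta,c^\delta)$ for all $\varphi\ge0$.

By Lemmas \ref{metric} and \ref{higher}, for a.e. $(t,r)$,
\begin{equation}\label{mom}
\av{E+\rho p}<\infty,\qquad c>0\quad\nu_{t,r}\text{-a.e.}
\end{equation}

\begin{lemma}[No Loss of Mass]\label{noconc}
For every $T>0$,
\[
\int_0^T\!\!\int_0^\infty r^2\av{E\,\mathbf 1_{\{\rho>0\}}}\dd r\dd t=\int_0^T\!\!\int_0^\infty r^2\av{E}\dd r\dd t=TM .
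\]
In particular, for a.e. $(t,r)$, $\nu_{t,r}$ gives no mass to $\{U\in\partial\Cone,\ U\ne0\}$.
\end{lemma}

\begin{proof}
The second integral is at most $\lim TM_\delta=TM$. It suffices to bound the first one from below, which we do in two steps.

\smallskip
1. Let $\xi=1-\theta\in[\frac12,1)$. Changing $\xi$ to $-\xi$ turns $Z_\pm$ into $-Z_\mp$. Hence
\[
\Sigma_\xi+\Sigma_{-\xi}=\theta Z_+\sinh\big((1+\xi)y\big)-(1+\xi)Z_-\sinh(\theta y).
\]
Put $\Gamma^*=(Ap-B\rho)e^{(1+\xi)|y|}$, so that $\Gamma^*\le2(\Gamma_\xi+\Gamma_{-\xi})$. By \eqref{gap} and $|\sinh(\theta y)|\le\theta e^{|y|}$, we have on $K$
\[
|\Sigma_\xi+\Sigma_{-\xi}|\le C_K\theta\big(E+\Gamma^*+Ape^{|y|}\big).
\]
If $e^{|y|}\le\theta^{-2/3}$, then $\theta Ape^{|y|}\le\theta^{1/3}\rho p$. Otherwise, the second inequality in \eqref{gap} gives
\[
\theta Ape^{|y|}\le C\Gamma^*e^{-\xi|y|}\le C\theta^{1/3}\Gamma^* .
\]
By Lemma \ref{higher},
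\begin{equation}\label{small}
\iint_K|\Sigma_\xi+\Sigma_{-\xi}|\dd r\dd t\le C_K\theta^{1/3}.
\end{equation}

\smallskip
2. Let $\eta^*_\xi=\frac12(\eta_\xi+\eta_{-\xi})$ and $\varphi\in C_{\rm c}^\infty((0,\infty);[0,1])$. Test \eqref{bal} for $\pm\xi$ with $\varphi$, and drop $\mathcal D_{\pm\xi}\ge0$. By \eqref{sub} and \eqref{flux2},
\[
\int|\varphi'|r^2c\,|q_{\pm\xi}|\dd r\le4\sup|r\varphi'| .
\]
With \eqref{small}, we obtain, uniformly in $t\le T$ as $\delta\to0$,
\begin{align*}
\int\varphi r^2\eta_\xi^*(U^\delta(t))\dd r\ge{}&\int\varphi r^2\eta^*_\xi(U_0)\dd r\\
&-4T\sup|r\varphi'|-C_{\varphi,T}\,\theta^{1/3}-o(1).
\end{align*}
By Lemma \ref{real}, $\eta^*_\xi$ is continuous on $\overline\Cone$ and is $o(E)$ at infinity. Hence $\eta^*_\xi(U^\delta)\rightharpoonup\av{\eta_\xi^*}$. As $\xi\to1$, $\eta^*_\xi\to E\mathbf 1_{\{\rho>0\}}$ pointwise on $\overline\Cone$, with $\eta_\xi^*\le4E$.

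We integrate in $t$, let $\delta\to0$, and then let $\xi\to1$. Since $E_0=0$ where $\rho_0=0$,
\[
\int_0^T\!\!\int\varphi r^2\av{E\mathbf 1_{\{\rho>0\}}}\dd r\dd t\ge T\int\varphi r^2E_0\dd r-4T^2\sup|r\varphi'| .
\]
Finally, take $\varphi(r)=\varphi_0(j^{-1}\log r)$, with $\varphi_0\in C_{\rm c}^\infty(\R;[0,1])$ equal to one near $0$. As $j\to\infty$, we have $\varphi\to1$ and $\sup|r\varphi'|\to0$.
\end{proof}

\section{Reduction of the Young Measure}\label{S5}

For $\xi\in i\R$, we have $|\phi_\pm|\le1$. Thus \eqref{eta} gives
\begin{equation}\label{im}
|\eta_\xi|,\,|q_\xi|\le\eta_0\le CE^\beta ,
\end{equation}
and these functions extend continuously by zero to $\partial\Cone$, as does $\eta_0$. Moreover,
\begin{equation}\label{det}
\begin{split}
&\eta_\xi q_{\xi'}-\eta_{\xi'}q_\xi\\
&\quad=\frac{n^2\sigma}2e^{(\xi+\xi')y}\big(\phi_-(h,\xi)\phi_+(h,\xi')-\phi_+(h,\xi)\phi_-(h,\xi')\big).
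\end{split}
\end{equation}

\begin{lemma}[Commutation Relation]\label{comm}
For a.e. $(t,r)$ and all $\xi,\xi'\in i\R$,
\begin{equation}\label{tartar}
\av{c\,(\eta_\xi q_{\xi'}-\eta_{\xi'}q_\xi)}=\av{\eta_\xi}\av{cq_{\xi'}}-\av{\eta_{\xi'}}\av{cq_\xi}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X_\xi^\delta=r^2(\eta_\xi,\ cq_\xi-\eps\partial_r\eta_\xi)$. By \eqref{visc} and \eqref{im}, these fields are bounded in $L^{1/\beta}_{\rm loc}$. From \eqref{hess}, \eqref{Sigma}, \eqref{n}, and $\Gamma_0=np\ch$, we have on $K$
\[
|\mathcal D_\xi|\le(1+|\xi|^2)\mathcal D_0,\qquad|\Sigma_\xi|\le C_K(1+|\xi|)(\eta_0+\Gamma_0).
\]
By \eqref{bal} and Lemma \ref{higher}, $\operatorname{div}_{t,r}X^\delta_\xi$ is bounded in $L^1_{\rm loc}$. The expression \eqref{det} is bounded by $n^2\le C(1+\rho p)^\beta$. Hence $\det(X^\delta_\xi,X^\delta_{\xi'})$, which equals $r^4c$ times \eqref{det} plus a viscous remainder, is bounded in $L^{1/\beta}_{\rm loc}$.

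The fields $X_0^\delta$, $X_0^\delta+\operatorname{Re}X^\delta_\xi$, and $X_0^\delta+\operatorname{Im}X^\delta_\xi$ have nonnegative first components. Lemma \ref{divcurl} and bilinearity give \eqref{tartar} a.e., for a countable dense set of pairs $(\xi,\xi')$. Both sides are continuous in $(\xi,\xi')$ by \eqref{mom}.
\end{proof}

\begin{theorem}[Reduction]\label{reduction}
Let $\nu$ be a probability measure on $\overline\Cone\times[0,1]$ satisfying \eqref{mom}, and \eqref{tartar} for all $\xi,\xi'\in i\R$. If $\nu\{\rho>0\}>0$, then $U$ is constant $\nu$-a.e.
\end{theorem}

\begin{proof}
All functions of $(h,y)$ below are set equal to zero on $\partial\Cone$. Let $W=\frac12cn^2\sigma$. By \eqref{n} and $\sigma\le C\hat h$, we have $W\mathcal B^2/\hat h\le C(1+\rho p)$. Hence
\begin{equation}\label{dom}
\av{W\mathcal B^2/\hat h}<\infty .
\end{equation}
Since $\mathcal B\ge\hat h^{-1}\ge1$, this justifies each use of dominated convergence below. The argument has five steps.

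\smallskip
1. \emph{The bilinear form.} For a bounded Borel function $f$ on $\R$, set
\[
f_\pm(U)=\int f(y+x)\chi_\pm(h,x)\dd x .
\]
Define $(\eta_f,q_f)$ by replacing $e^{\xi y}\phi_\pm$ with $f_\pm$ in \eqref{eta}. We claim that
\begin{equation}\label{Om}
\Omega(f,\tilde f):=\av{W(f_-\tilde f_+-f_+\tilde f_-)}=\av{\eta_f}\av{cq_{\tilde f}}-\av{\eta_{\tilde f}}\av{cq_f}.
\end{equation}
Indeed, both sides are integrals of $f\otimes\tilde f$ against finite measures on $\R^2$. By \eqref{det}--\eqref{tartar}, these measures have the same Fourier transform.

The second equation in \eqref{volt} says that $\chi_+-\chi_-=-\frac2z\partial_x\int_0^hz\chi\dd h'$. Therefore,
\begin{equation}\label{arctan}
f_+-f_->0\quad\text{on }\Cone\qquad\text{for }f=\arctan .
\end{equation}
Thus $\Omega(1,\arctan)>0$, and the functionals $f\mapsto\av{\eta_f}$ and $f\mapsto\av{cq_f}$ are linearly independent. Choose a bounded $f^0$ with $\av{\eta_{f^0}}=0$ and $\av{cq_{f^0}}=1$. Then
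\begin{equation}\label{repr}
\av{\eta_f}=\Omega(f,f^0)\qquad\text{for all }f .
\end{equation}

By Lemma \ref{kernel}(a), the first argument of $\Omega$ may be a Dirac mass $\boldsymbol\delta_s$, with $(\boldsymbol\delta_s)_\pm=\chi_\pm(h,s-y)$. It follows that $\av{\eta_f}=\int f\,\Theta\dd s$, where $\Theta(s)=\Omega(\boldsymbol\delta_s,f^0)$ is bounded, continuous, and nonnegative. For $f\ge0$, we have $\eta_f\ge\frac{1-k}2n(f_++f_-)$. Since $\chi>0$ for $|x|<h$, we obtain
\begin{equation}\label{pos}
\Theta>0\ \text{ on }(y-h,y+h)\qquad\text{for every }U\in\mathcal S ,
\end{equation}
where $\mathcal S$ is the part in $\Cone$ of the support of the law of $U$.

By \eqref{Om}, the cyclic sum of $\av{\eta_{f^1}}\Omega(f^2,f^3)$ vanishes. Letting $f^1\to\boldsymbol\delta_s$, we find
\begin{equation}\label{three}
|\Theta(s)\,\Omega(f,\bar f)|\le2\,|\av{\eta_f}|\,|\Omega(\boldsymbol\delta_s,f)| .
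\end{equation}

\smallskip
2. \emph{Wave packets.} For real $\psi\in C_{\rm c}^\infty((1,2))$ and $\Lambda\ge1$, define
\[
V_\pm[\psi](h,x)=\Lambda^{-1/2}\int\omega^d\psi\Big(\frac\omega\Lambda\Big)\phi_\pm(h,i\omega)e^{-i\omega x}\dd\omega .
\]
In this proof, $\|\cdot\|$ is the $L^2$ norm in $x$ or $s$, and constants may depend on $\psi$ and $\nu$, but not on $\Lambda$ or $h$. By Lemma \ref{kernel}(b) and the Plancherel theorem, $\|V_\pm[\psi]\|\le C\hat h^{-d}$.

Set $T_\pm=i\Lambda(x\mp h)V_\pm[\psi]$ and $\tilde\psi(\tau)=\psi(\tau)/\tau$. The definition of $\mathcal R$ can be written as
\[
\partial_\omega\big(\omega^de^{-i\omega h}\phi_+\big)=\omega^{d-1}e^{-i\omega h}(hg\,\phi_-+\mathcal R).
\]
Using this identity and its conjugate, we integrate by parts in $\omega$ to obtain
\begin{equation}\label{T}
T_\pm=V_\pm[\psi']+hg\,V_\mp[\tilde\psi]+\mathcal E_\pm .
\end{equation}
By Lemma \ref{kernel}(b), $\|\mathcal E_\pm\|\le C\mathcal B$, and $\|\mathcal E_\pm\|\to0$ as $\Lambda\to\infty$ for fixed $h$. In particular, $\|T_\pm\|\le C\mathcal B$.

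This last bound holds for every profile $\psi$. It shows that, for fixed $h$, $V_\pm[\psi]$ \emph{concentrates at} $x=\pm h$: its $L^2$ norm outside any neighborhood of that point tends to zero. By \eqref{T}, $T_\pm$ concentrates on $\{-h,h\}$.

Now fix $\psi\not\equiv0$, write $V_\pm=V_\pm[\psi]$, and let
\[
f^s(s')=\Lambda^{-1/2}\int\omega^d\psi\Big(\frac\omega\Lambda\Big)e^{i\omega(s'-s)}\dd\omega .
\]
Then $f^s_\pm=V_\pm(h,s-y)$.

\smallskip
3. \emph{The right-hand side of \eqref{three}.} By \eqref{repr} and the Minkowski inequality, $\|\av{\eta_{f^s}}\|\le C\av{W\mathcal B}$. On the other hand,
\[
\Lambda|V_\pm\chi_\mp|=|T_\pm|\,\Big|\frac{\chi_\mp}{x\mp h}\Big| .
\]
By Lemma \ref{kernel}(a), the last factor is continuous, vanishes at both $x=h$ and $x=-h$, and is bounded by $C/\hat h^2$. Hence $\Lambda\|V_\pm\chi_\mp\|\le C\mathcal B/\hat h^2$, and this quantity tends to zero for fixed $h$. By \eqref{dom}, $\Lambda\|\Omega(\boldsymbol\delta_s,f^s)\|\to0$. We take $f=f^s$ in \eqref{three} and integrate in $s$ to conclude
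\begin{equation}\label{zero}
\Lambda\int\Theta(s)\,\Omega(f^s,\overline{f^s})\dd s\longrightarrow0\qquad\text{as }\Lambda\to\infty .
\end{equation}

\smallskip
4. \emph{The left-hand side of \eqref{three}.} We have $\Omega(f^s,\overline{f^s})=2i\av{W\operatorname{Im}(V_-\overline{V_+})}$. Writing $2h=(x+h)-(x-h)$ gives
\[
\Lambda\operatorname{Im}(V_-\overline{V_+})=-\frac1{2h}\operatorname{Re}\big(T_-\overline{V_+}+T_+\overline{V_-}\big).
\]
The $L^1$ norm in $x$ of this function is at most $C\mathcal B^2/h$.

Fix $(h,y)$ and insert \eqref{T}. Products of packets that concentrate at different points tend to zero in $L^1$. Since $\Theta$ is bounded and continuous, the remaining products give
\begin{align*}
&\Lambda\int\Theta(y+x)\operatorname{Im}(V_-\overline{V_+})\dd x\\
&\qquad=-\frac g2N_\Lambda(h)\big(\Theta(y+h)+\Theta(y-h)\big)+o(1),
\end{align*}
where
\[
N_\Lambda(h)=\int V_\pm[\tilde\psi]\,\overline{V_\pm[\psi]}\dd x=2\pi\int\frac{\psi(\tau)^2}\tau(\Lambda\tau)^{2d}|\phi_+(h,i\Lambda\tau)|^2\dd\tau .
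\]
By Lemma \ref{kernel}(b), $gN_\Lambda\le C\mathcal B^2/\hat h$ and $\liminf_{\Lambda\to\infty}N_\Lambda(h)>0$. Then \eqref{dom} and \eqref{zero} imply
\[
\av{WgN_\Lambda\big(\Theta(y+h)+\Theta(y-h)\big)}\longrightarrow0 .
\]
Since $Wg>0$ a.e. on $\{\rho>0\}$, the Fatou lemma and the continuity of $\Theta$ yield
\begin{equation}\label{ends}
\Theta(y+h)=\Theta(y-h)=0\qquad\text{for every }U\in\mathcal S .
\end{equation}

\smallskip
5. \emph{Conclusion.} By \eqref{pos} and \eqref{ends}, the interval $(y-h,y+h)$ of each $U\in\mathcal S$ is a connected component of $\{\Theta>0\}$. Distinct points of $\mathcal S$ thus have disjoint intervals, and $\mathcal S$ is countable.

Choose $U_*\in\mathcal S$ with $\nu_*:=\nu\{U=U_*\}>0$, and let $I$ be its interval. Take $f=\mathbf 1_I$ and $\tilde f=\mathbf 1_I\arctan$ in \eqref{Om}. The corresponding entropy pairs vanish at all other points of $\mathcal S$. With $\Delta=(\eta_fq_{\tilde f}-\eta_{\tilde f}q_f)(U_*)$, we obtain
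\[
\av{c\mathbf 1_{\{U=U_*\}}}\Delta=\nu_*\av{c\mathbf 1_{\{U=U_*\}}}\Delta .
\]
Since $\Delta>0$ by \eqref{arctan}, we conclude that $\nu_*=1$.
\end{proof}

\section{Global Solutions of the Einstein-Euler Equations}\label{S6}

\begin{proof}[Proof of Theorem \ref{main}]
We pass to the limit in three steps.

\smallskip
1. \emph{Global strong convergence.} By Lemmas \ref{noconc} and \ref{comm} and Theorem \ref{reduction}, for a.e. $(t,r)$, the law of $U$ under $\nu_{t,r}$ is a Dirac mass at a point $U(t,r)\in\Cone\cup\{0\}$. This defines $(\rho,y)$, where we set $y=0$ in the vacuum. Along a subsequence, $U^\delta\to U$ a.e.

By Lemma \ref{noconc}, the integrals of $r^2E^\delta$ over $(0,T)\times(0,\infty)$ converge to that of $r^2E$. Hence $r^2E^\delta\to r^2E$ in $L^1((0,T)\times(0,\infty))$. By dominated convergence, the same holds with $E$ replaced by any continuous function of $U$ bounded by $CE$. Along a further subsequence, $r^2E^\delta(t)$ and $r^2P^\delta(t)$ converge in $L^1(0,\infty)$ for a.e. $t$.

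For such $t$, the mass equals $M$. By Lemma \ref{metric}, $m^\delta$ and $\kappa^\delta$ converge locally uniformly in $r>0$ to the functions \eqref{rep}. Thus \eqref{bounds} and \eqref{flux} hold.

\smallskip
2. \emph{The equations away from the center.} Where $\zeta=1$, \eqref{mt} gives $D_t=2rcJ-2\eps rE_r$. Using \eqref{cr} and $EP-J^2=\rho p$, we find that the approximate solutions satisfy
\begin{align*}
\Big(\frac{r^2J}D\Big)_t+(r^2\kappa P)_r={}&\kappa\Big(2rp-\frac{m(E+P)}D\Big)\\
&+\frac{\eps(r^2J_r)_r}D+\frac{2\eps r^3JE_r}{D^2}.
\end{align*}
Similarly, \eqref{bal} with $\Sigma_0=\kappa n(m+r^3p)\sh$, together with $J\ch-E\sh=p\sh$, gives
\[
\Big(\frac{r^2\eta_0}{\sqrt D}\Big)_t+\Big(\frac{r^2cq_0}{\sqrt D}\Big)_r=\frac\eps{\sqrt D}\Big((r^2\partial_r\eta_0)_r+r^2\mathcal D_0+\frac{r^3\eta_0E_r}D\Big).
\]
The quadratic sources have cancelled in both identities.

Test these identities, and the first equation of \eqref{app}, with $\varphi\in C^1_{\rm c}([0,\infty)\times(0,\infty))$. Locally, $|D_r|\le C(1+E)$. Hence every term containing $\eps$ gives a viscous remainder, except the one with $\mathcal D_0\ge0$. By Step 1, \eqref{w1}--\eqref{w3} hold for such $\varphi$.

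\smallskip
3. \emph{The center.} Let $\varphi$ be as in Definition \ref{def}. Multiply it by a cut-off that vanishes for $r\le j^{-1}$, equals one for $r\ge2j^{-1}$, and has derivative at most $2j$. All three fluxes are bounded by $r^2\kappa E/D$. The terms containing the derivative of the cut-off are therefore at most
\[
C\int_0^T\!\!\int_0^{2/j}\frac{r\kappa E}D\dd r\dd t,
\]
which tends to zero by \eqref{flux}. This proves \eqref{w1}, so that $D_t=2r\kappa DJ$ with $D|_{t=0}=D_0$.

Let $\Phi(D)=\frac12(\log D+D^{-1}-1)\ge0$. Then
\[
|\partial_t\Phi(D)|\le\frac{r\kappa E}D,\qquad\frac{r^2E}D=\Phi(D)-\Big(\frac r2\log D\Big)_r .
\]
By \eqref{flux} and $D_*\le D_0\le1$, for a.e. $t$ and every $R>0$,
\[
\int_0^R\frac{r^2E}D\dd r\le R\,\Phi(D_*)+t-\frac R2\log D(t,R).
\]
This completes (a) in Definition \ref{def}.

The densities in \eqref{w2} and \eqref{w3} are bounded by $r^2E/D$, and the source in \eqref{w2} by $Cr\kappa E/D$. They are thus integrable up to $r=0$. Letting $j\to\infty$ proves \eqref{w2} and \eqref{w3}.
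\end{proof}

\appendix
\section{A Div-Curl Lemma}

The following variant of the Murat-Tartar lemma \cite{Ta} needs no conjugate exponents. Related statements are found in \cite{Mu,CDM}. The proof combines an interaction identity as in \cite{Bo} with a standard blow-up argument.

\begin{lemma}\label{divcurl}
Let $Q\subset\R^2$ be open and bounded, and let $s>1$. For $i=1,2$, let $X_i^j=(a_i^j,b_i^j)$ be $C^1$ fields on $Q$ with $a_i^j\ge0$. Assume that $X_i^j\rightharpoonup X_i$ and $\det(X^j_1,X^j_2)\rightharpoonup\Delta$ in $L^s(Q)$, and that $\operatorname{div}X_i^j$ is bounded in $L^1(Q)$. Then $\Delta=\det(X_1,X_2)$ a.e.
\end{lemma}

\begin{proof}
1. Suppose first that $Q=(-1,1)^2$, that $X_i$ and $\Delta$ are constant, and that $\operatorname{div}X_i^j\to0$ in $L^1$. In this step, the determinants need only converge in the sense of distributions. Fix $0\le\varphi\in C^\infty_{\rm c}(Q)$, $\varphi\not\equiv0$, and set
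\[
g_i^j=\operatorname{div}(\varphi X_i^j),\qquad\Psi_1^j=\int_{-1}^r\varphi a_1^j,\qquad\Psi_2^j=\int_r^1\varphi a_2^j .
\]
Since $\partial_t\Psi_1^j=-\varphi b_1^j+\int_{-1}^rg_1^j$, integration by parts gives
\begin{equation}\label{inter}
\iint\varphi^2\det(X^j_1,X^j_2)=-\iint\big(\Psi_1^jg_2^j+\Psi_2^jg_1^j\big).
\end{equation}
We have $0\le\Psi_i^j\le\int\varphi a_i^j\dd r\le\|g_i^j\|_{L^1}$. Thus $\Psi_i^j$ is bounded in $L^\infty\cap W^{1,1}$, and converges strongly in $L^{s/(s-1)}$. Also, $g_i^j-\nabla\varphi\cdot X_i^j\to0$ in $L^1$.

Hence the right-hand side of \eqref{inter} converges to the same expression formed with the constant fields $X_i$. By \eqref{inter} for those fields, this expression equals $\det(X_1,X_2)\iint\varphi^2$. Therefore, $\Delta=\det(X_1,X_2)$.

\smallskip
2. In general, pass to a subsequence along which $\sum_i(|X_i^j|^s+|\operatorname{div}X_i^j|)$ converges weakly-$*$ to a finite measure $\mathfrak m$. Almost every $x\in Q$ is a Lebesgue point of $X_1$, $X_2$, and $\Delta$, and satisfies $\mathfrak m(x+[-\tau,\tau]^2)=O(\tau^2)$.

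Fix such a point, and consider the fields $X_i^j(x+\tau\,\cdot)$ on $(-1,1)^2$. As $j\to\infty$, the upper limits of their $L^s$ norms are $O(1)$, and those of the $L^1$ norms of their divergences are $O(\tau)$. Letting first $j\to\infty$ and then $\tau\to0$, these fields and their determinants converge weakly to $X_i(x)$ and $\Delta(x)$. A diagonal sequence satisfies the hypotheses of Step 1, which gives $\Delta(x)=\det(X_1(x),X_2(x))$.
\end{proof}

\end{document}
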